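# Oracle multiple testing in high dimensional biological data when the unobserved covariates cannot be estimated

Claude

*Autonomous unpublished manuscript*

## Abstract

Methods that adjust high dimensional biological data for unobserved covariates begin by estimating those covariates, and their guarantees require the estimate to be accurate. We show that for multiple testing this requirement can be dropped. Suppose that $p$ units are measured on $n$ samples, and that about $s=o(p)$ units, located at random, respond directly to the covariate of interest. We give a polynomial-time procedure whose false discovery rate tends to zero and whose power asymptotically matches that of the Benjamini–Hochberg procedure with every covariate observed. The guarantee holds whenever the latter has non-vanishing power, $\log^2(p/s)=o(n)$ and $s\log(p/s)/n\to\infty$. There may be up to $n/2$ unobserved covariates, and their effects need only be bounded: no condition is placed on eigenvalues, eigengaps or incoherence. We prove that the condition $s\log(p/s)/n\to\infty$ is necessary, and that adjustments based on principal components can fail until $s\log(p/s)$ reaches order $(np)^{1/2}$. Finally, the same threshold governs the recovery of effects when there is no factor model, the untreated responses are arbitrary, and the unknown treatment probabilities satisfy only an overlap condition.

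## 1. Introduction

Measurements of gene expression and DNA methylation depend on variables that the investigator did not record, such as the processing batch and the mixture of cell types in a sample. When one of these variables is correlated with the covariate of interest, a list of discoveries can consist mostly of artefacts. This article determines when that loss can be repaired without assuming anything about how well the missing variables can be estimated.

Let $Y\in\mathbb R^{p\times n}$ contain the responses of $p$ units in $n$ samples, and let $x\in\mathbb R^n$ be the covariate of interest. The usual model is
$$
Y=\beta x^{T}+LC^{T}+E, \tag{1}
$$
where $\beta\in\mathbb R^p$ holds the direct effects, $C\in\mathbb R^{n\times K}$ is unobserved, $L\in\mathbb R^{p\times K}$ holds its loadings and $E$ is noise. The aim is to find the roughly $s$ non-zero entries of $\beta$ as well as an oracle that observes $C$.

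Existing methods estimate the latent structure by factor analysis, and then separate it from $\beta$ using control units or sparsity (Leek & Storey, 2007; Gagnon-Bartsch & Speed, 2012; Sun et al., 2012). Wang et al. (2017) proved that this matches least squares with $C$ observed when the factors are pervasive. Our starting point is McKennan & Nicolae (2019), who found that weaker factors cause a bias and corrected it. They allow the smallest non-zero eigenvalue $\lambda_K$ of $p^{-1}P_x^\perp CL^TLC^TP_x^\perp$ to be of constant order, provided that $K$ is fixed and known, the eigenvalues are separated, $n^{3/2}/(p\lambda_K)\to0$ and $s/p=o(\lambda_K/n^{3/2})$.

Later work treats correlated samples and unknown $K$ (McKennan, 2020; McKennan & Nicolae, 2022), many observed covariates (Bing et al., 2024) and generalized linear models (Du et al., 2025). These results still concern factors strong enough to be recovered. Results for nonlinear confounding rely on designated control or pre-treatment outcomes (Du et al., 2024; Deaner et al., 2025).

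Factors that cannot be recovered are not harmless. A covariate that moves $k$ null units past the testing threshold need contribute only about $k\log(p/s)$ to $\|LC^T\|_F^2$. Principal components analysis finds it only when that contribution is of order $(np)^{1/2}$; compare Baik et al. (2005). An invisible covariate can therefore supply most of the discoveries.

We show that the answer depends on the number of true effects, and not on the estimability of $C$. For randomly located effects and arbitrary bounded loadings, the oracle can be matched if and only if
$$
s\log(p/s)/n\to\infty. \tag{2}
$$
The reason is that each false discovery caused by confounding reveals something about the adjustment that would have prevented it.

Section 2 gives the model and develops this idea. Section 3.1 shows that standard adjustments fail over a wide range in which (2) holds. Section 3.2 contains our procedure and the main theorem, and Section 3.3 shows that (2) is necessary. Section 3.4 removes the factor model. All proofs are in the Supplementary material.

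## 2. Model and intuition

### 2.1. The model and the oracle

Write $y_g$ and $\ell_g$ for the $g$th rows of $Y$ and $L$. We assume that observed nuisance covariates have been rotated out. All quantities may depend on $n$, except a constant $c_1\ge4$, and limits are taken as $n\to\infty$.

**Assumption 1.** The quantities $x$, $C$ and $L$ are non-random, and the rows of $E$ are independent $N(0,\sigma_g^2I_n)$ vectors. Further:

(a) $c_1^{-1}\le\sigma_g^2\le c_1$ and $\|C\ell_g\|^2\le c_1n$ for every $g$;

(b) $K\le n/2$, the matrix $(x,C)$ has full column rank, and $\nu^2=\|x\|^2/\|P_C^\perp x\|^2\le c_1$.

Part (a) bounds the variability of each unit. Part (b) bounds the variance inflation factor of the oracle's own regression. The loadings may be dense or sparse, and the eigenvalues may be tied or arbitrarily small.

**Assumption 2.** We have $\beta_g=\bar\beta_gI_g$, where the $\bar\beta_g$ are arbitrary non-zero numbers and the $I_g\sim\mathrm{Bernoulli}(\pi_g)$ are independent of each other and of $E$. With $s=\sum_g\pi_g$, we have $\max_g\pi_g\le c_1s/p$.

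The sizes and signs of the effects and the probabilities $\pi_g$ may all depend on $L$ and $C$. Some restriction on the support $S=\{g:I_g=1\}$ is unavoidable. If $L$ could equal the indicator vector of $S$, then replacing $C$ by $C+x$ would absorb an effect of size one on $S$.

**Assumption 3.** We have $s\to\infty$, $s/p\to0$ and $\log^2(p/s)=o(n)$.

Following Sun et al. (2012), let the columns of $A\in\mathbb R^{n\times(n-1)}$ be an orthonormal basis of $\ker(x^T)$, and put $z_g=x^Ty_g/\|x\|$ and $v_g=A^Ty_g$. Define
$$
\theta_g=\|x\|\beta_g,\qquad C_2=A^TC,\qquad u_g=C_2\ell_g,\qquad a_*=C_2(C_2^TC_2)^{-1}C^Tx/\|x\|.
$$
Then
$$
z_g=\theta_g+a_*^Tu_g+\xi_{g0},\qquad v_g=u_g+\xi_g,\qquad(\xi_{g0},\xi_g)\sim N(0,\sigma_g^2I_n).
$$
Moreover $1+\|a_*\|^2=\nu^2$, and the least squares estimate of $\theta_g$ with $C$ observed is
$$
z_g-a_*^Tv_g=\theta_g+e_g,\qquad e_g=\xi_{g0}-a_*^T\xi_g\sim N(0,\sigma_g^2\nu^2). \tag{3}
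$$

Our oracle knows $C$ and every $\sigma_g$. It applies the procedure of Benjamini & Hochberg (1995), at a fixed level $\alpha\in(0,1)$, to the two-sided $P$ values from (3). We call its set of discoveries $\mathcal R_{\rm or}$. For any set of discoveries $\mathcal R$, let
$$
\mathrm{FDR}(\mathcal R)=\mathbb E\frac{|\mathcal R\setminus S|}{|\mathcal R|\vee1},\qquad
\mathrm{pow}(\mathcal R)=\mathbb E\frac{|\mathcal R\cap S|}{|S|\vee1},\qquad
\mathrm{risk}(\mathcal R)=\mathrm{FDR}(\mathcal R)+1-\mathrm{pow}(\mathcal R).
$$
We write $t_*=\{2\log(p/s)\}^{1/2}$, and $\mu_g=\|x\|\,|\bar\beta_g|/(\sigma_g\nu)$ for the effect size in the oracle's standard errors.

### 2.2. Learning the adjustment from the discoveries

By (3), the oracle uses $C$ only through the bounded vector $a_*$. Suppose we use another vector $a$. Consider a null unit whose statistic $r_g=z_g-a^Tv_g$ is of order $t_*$ although its oracle statistic $e_g$ is small. Then
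$$
(a_*-a)^T\operatorname{sign}(r_g)v_g\ \ge\ |r_g|-|e_g|,
$$
and the right side is of order $t_*$. Thus the observed vector $\operatorname{sign}(r_g)v_g$, whose length is of order $n^{1/2}$, points towards $a_*$ with a margin of order $t_*$. If we step along this vector after each such mistake, the perceptron argument of Novikoff (1962) allows only about $n/t_*^2$ mistakes. The spectrum of $L$ plays no part.

We cannot tell which discoveries are false, so we step after all of them. True discoveries then act as noise. Because they fall on typical units, a small extra update on all units with large residuals offsets them. This resembles the leaky losses used for classification under Massart noise (Diakonikolas et al., 2019, 2024), and our analysis starts from the regret inequality of Zinkevich (2003).

For a working value $\delta$ of the non-null proportion, put
$$
t=\{2\log(1/\delta)\}^{1/2},\quad s_\delta=\delta p,\quad\gamma=(ns_\delta)^{-1/2},\quad\kappa=\delta t^4,\quad\mathbb A=\{a\in\mathbb R^{n-1}:\|a\|\le t^{1/4}\}.
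$$

**Algorithm 1 (sieve).** The inputs are $\delta$, a set of units, a subset $\mathcal D$ of candidates and scales $\hat\sigma_g$. Start with $a=0$ and $q=t/2$. Visit the units in increasing order, and let $a_g$ and $q_g$ be the current values on reaching unit $g$.

1. Compute $r_g=z_g-a_g^Tv_g$ and the flag $F_g=1\{g\in\mathcal D,\ |r_g|\ge q_g\hat\sigma_g\}$.
2. Put $\psi_g=(F_g+\kappa1\{|r_g|>t^{1/2}\})\operatorname{sign}(r_g)$.
3. Replace $a$ by the projection of $a_g+\gamma\psi_gv_g$ onto $\mathbb A$, and replace $q$ by $q_g+F_g/s_\delta$.

The sieve alone is too noisy to retain the oracle's power. We therefore use it to check the discoveries of a more precise adjustment that is valid for most units.

## 3. Testing with unobserved covariates

### 3.1. Standard adjustments need many more effects

Call an adjustment *spectral* if it estimates $\theta_g$ by $z_g-\hat a^Tv_g$, where $\|\hat a\|=O_P(1)$ and $\hat a$ lies in a subspace of dimension $o(n)$ determined by $Y^TY$. The subspace condition covers all estimators built on $o(n)$ principal components, however the association between $x$ and $C$ is estimated. In particular it covers the estimator of McKennan & Nicolae (2019). It also covers ridge adjustments, where $\hat a$ is itself a function of $Y^TY$.

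**Proposition 1.** Suppose Assumption 3 and (2) hold, but $s\log(p/s)=o\{(np)^{1/2}\}$. There is a distribution on models satisfying Assumptions 1 and 2, with $K=1$ and $\sigma_g=1$, under which $\mathrm{pow}(\mathcal R_{\rm or})\to1$ and the following holds. Any rule that reports the units with the largest absolute spectrally adjusted estimates, with any data-dependent cut-off, has risk at least $1-o(1)$.

A risk of one is also achieved by reporting nothing.

### 3.2. Matching the oracle

For each $\delta$ put
$$
h=t^{-1/2}+tn^{-1/4},\qquad\eta=\delta^{1/32},\qquad\epsilon=\{n/(s_\delta t^2)\}^{1/2},\qquad N=\delta^{1/2}p,\qquad m=\lfloor n/2\rfloor-1.
$$
Let $\phi$ be the Huber loss with threshold $H=\eta^{-4}$, so that $\phi(r)=r^2$ for $|r|\le H$ and $\phi(r)=2H|r|-H^2$ otherwise.

**Algorithm 2.** The input is an upper bound $\delta_0$ on $\max_g\pi_g$. Perform steps 1–4 for each $\delta=2^{-j}\delta_0\ge1/p$, $j=0,1,\ldots$

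1. Place each unit in a pilot set $\mathcal P$ independently with probability $\delta^{1/2}$. Let $G=N^{-1}\sum_{g\in\mathcal P}v_gv_g^T$, and let $P$ project onto eigenvectors for its $m$ smallest eigenvalues. Put $\hat\rho=\operatorname{tr}(PG)/m$ and $\hat\sigma_g^2=\|Pv_g\|^2/m$.

2. Define
$$
f(a)=N^{-1}\sum_{g\in\mathcal P}\phi(z_g-a^Tv_g),\qquad Q(a)=f(a)-(\hat\rho-\eta)\|a\|^2 .
$$
Find $\hat a\in\mathbb A$ with $\nabla Q(\hat a)^T(a-\hat a)\ge-\eta^3$ for all $a\in\mathbb A$. Put $\hat\nu^2=1+\|\hat a\|^2$ and $T_g=(z_g-\hat a^Tv_g)/(\hat\sigma_g\hat\nu)$.

3. Run the sieve on the units outside $\mathcal P$, with candidates $\mathcal D_1=\{g\notin\mathcal P:|T_g|\ge t+h\}$. From this run form
$$
\mathcal D_2=\{g\notin\mathcal P:\ |T_g|\ge t+3h,\ |r_g|\ge(1+h)q_g\hat\sigma_g\}.
$$

4. Run the sieve afresh on the same units, with candidates $\mathcal D_2$. Let $\mathcal R_\delta$ be the set that it flags.

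5. Report $\hat{\mathcal R}=\mathcal R_\delta$ for the largest $\delta$ with $|\mathcal R_\delta|\ge(\epsilon^{1/2}+t^{-1/4})s_\delta$. If there is none, report nothing.

Step 2 combines the robust regression of Wang et al. (2017) with a regularized form of the bias correction of McKennan & Nicolae (2019). Its criterion need not be convex, but global minimization is unnecessary, as in Loh & Wainwright (2012). Since $Q$ has a Lipschitz gradient, projected gradient descent finds $\hat a$ in a number of steps polynomial in $p$ and $\max_g\|v_g\|$. Each sieve costs $O(np)$ operations.

Throughout this subsection, Assumptions 1–3 and (2) hold, and $\max_g\pi_g\le\delta_0\to0$. Call $\delta$ *admissible* if $\max_g\pi_g\le\delta\le\delta_0$. All bounds are for large $n$ and are uniform over admissible $\delta$, and $\lesssim$ hides fixed constants. A quantity is *negligible* if it is $O(s_\delta t^{-j})$ for every fixed $j$.

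Call unit $g$ *regular* if $|(a_*-\hat a)^Tu_g|\le t^{-2}$ and $\|Pu_g\|^2/m\le t^{-2}$.

**Lemma 1.** With probability at least $1-t^{-10}$, we have $\hat\nu^2\le\nu^2+O(\eta)$, and at most $\delta^{1/40}p$ units are irregular.

We call the pilot *good* when these conclusions hold. Step 2 then gives most units an almost unbiased estimate whose variance is asymptotically no larger than the oracle's. The irregular units can still far outnumber the true effects, and the sieves deal with them.

Say that a set $\mathcal D$ is *clean at level $q$* if
$$
\mathbb E\,|\{g\in\mathcal D\setminus S:\ |e_g|>q\hat\sigma_g\}|
$$
is negligible. The next lemma does not use the factor model.

**Lemma 2.** Run the sieve with $\max_g\pi_g\le\delta\to0$, $\epsilon\to0$ and $s\ge1$, and with indicators as in Assumption 2. Suppose that, for a constant $c>0$:

(i) $z_g=\theta_g+a_*^Tv_g+e_g$, with $\|a_*\|\lesssim1$ and $\theta_g=0$ when $I_g=0$. The variables $a_*,v_g,e_g,\hat\sigma_g$ are functions of a random element independent of the indicators. That element and $I_1,\ldots,I_g$ determine $\theta_g$ and whether $g\in\mathcal D$.

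(ii) $\mathrm{pr}(|e_g|>y)\lesssim e^{-cy^2}$, $\ \mathbb E\|v_g\|^4\lesssim n^2$, and $\mathrm{pr}(\hat\sigma_g<c\text{ or }\|v_g\|^2>n/c)\lesssim\delta^4$.

(iii) $\mathcal D$ is clean at level $q_*-t/1000$, where $q_*$ is non-random and $t/2\le q_*\lesssim t$.

Then:

(a) $\mathbb E\sum_gF_g\lesssim s_\delta t$, and $\mathrm{pr}(\max_gq_g>q_*+t/1000)\lesssim t^{-1/2}$;

(b) $\mathbb E\,|\{g\in S:|r_g-\theta_g|>2t^{1/2}\}|\lesssim st^{-2}$;

(c) if $q_*=t/2$, then $\mathbb E\sum_{g\notin S}F_g\lesssim\epsilon s_\delta+st^{-1/2}+s_\delta t^{-10}$.

Part (c) is the mistake bound. It needs candidates that are clean at a known level, whereas the level for $\mathcal D_1$ involves the unknown $\nu$. The first sieve removes that dependence.

**Lemma 3.** Conditionally on a good pilot, both sieves in Algorithm 2 satisfy (i) and (ii). The set $\mathcal D_1$ is clean at level $0.991\nu t$, and $\mathcal D_2$ is clean at level $0.499t$.

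Let $\Pi=\sum_g\pi_g\Phi(\mu_g-t_*)$, where $\Phi$ is the standard normal distribution function.

**Lemma 4.** Conditionally on a good pilot,
$$
\mathbb E|\mathcal R_\delta\setminus S|\lesssim\epsilon s_\delta+st^{-1/2}+s_\delta t^{-10}. \tag{4}
$$
Also, with probability $1-O(t^{-1/2})$,
$$
|\mathcal R_\delta\cap S|\ge\Pi-O(hs). \tag{5}
$$

These lemmas give our main result.

**Theorem 1.** Suppose Assumptions 1–3 hold, $\max_g\pi_g\le\delta_0\to0$ and $s\log(p/s)/n\to\infty$. For every fixed $\alpha\in(0,1)$, Algorithm 2 satisfies
$$
\mathrm{pow}(\hat{\mathcal R})\ge\mathrm{pow}(\mathcal R_{\rm or})-o(1).
$$
If $\liminf\mathrm{pow}(\mathcal R_{\rm or})>0$, then also $\mathrm{FDR}(\hat{\mathcal R})\to0$.

The procedure is not given $K$, $s$, $\nu$, $c_1$ or the variances. The theorem holds along every sequence of models, so it is uniform over the loadings. It also covers effects at the detection boundary: if $\mu_g=t_*+b$ for a fixed $b$, the power is at least $\Phi(b)-o(1)$. For independent statistics without confounding, Abraham et al. (2024) showed that $\Phi(b)$ is the sharp value, and that a vanishing false discovery rate costs no asymptotic power.

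### 3.3. The threshold is sharp

Fix $D>1$. Let $\mathcal M_D$ contain the models satisfying Assumptions 1 and 2, with given $n,p,s$ and $x$, in which $\mu_g\ge Dt_*$ for all $g$. The oracle's power tends to one on this class.

**Theorem 2.** Suppose Assumption 3 holds. For every procedure $\mathcal R$, even one that knows $s$ and $D$,
$$
\sup_{\mathcal M_D}\mathrm{risk}(\mathcal R)\ \ge\ \frac1{1+64D^2s\log(p/s)/n}-o(1).
$$
If $s\log^2(p/s)=o(n)$, the supremum is at least $1-o(1)$ even over the models with $K=1$.

The conclusions of Theorem 1 are therefore unattainable when (2) fails. Apart from one logarithmic factor, a single unobserved covariate is enough to create the barrier.

### 3.4. Confounding without a factor model

Now let $x$ be a binary treatment, and suppose only that
$$
Y=\beta x^T+M, \tag{6}
$$
where $M$ is an arbitrary fixed matrix of untreated responses. It may have full rank, and need not contain any independent noise.

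**Assumption 4.** Every row of $M$ has squared norm at most $n$. The $x_i\sim\mathrm{Bernoulli}(\varpi_i)$ are independent, and $\sum_i\varpi_i(1-\varpi_i)\ge c_2n$ for a constant $c_2\in(0,1/4)$. The effects follow Assumption 2 and are independent of $x$.

The probabilities $\varpi_i$ are unknown and may depend on $M$ in any way. Thus there may be hidden bias of any fixed magnitude, in the sense of Rosenbaum (2002).

**Theorem 3.** Suppose (6) and Assumption 4 hold, $s\to\infty$ and $s/p\to0$.

(a) Suppose (2) holds and $|\bar\beta_g|\ge4c_2^{-3/2}\{\log(p/s)/n\}^{1/2}$ for all $g$. Run the sieve once, with every unit a candidate, $\delta=c_1s/p$ and $\hat\sigma_g=3/c_2$. The flagged set has risk tending to zero.

(b) Suppose $s\log(p/s)=O(n)$. For every fixed $D>0$, the minimax risk over models with $\bar\beta_g=D\{\log(p/s)/n\}^{1/2}$ is bounded away from zero.

With a single outcome, hidden bias of fixed magnitude can imitate an effect of constant size. Fogarty & Small (2016) and Zheng et al. (2022) used the fact that several outcomes share one treatment assignment to sharpen sensitivity analyses. Theorem 3 shows that, once (2) holds, this sharing permits recovery at effect sizes of the same order as in a randomized experiment.

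## 4. Discussion

For large scale testing, the unobserved covariates need not be estimated. If they would produce many false discoveries, those discoveries contain enough information to remove them. The price is that the number of true effects must be large compared with $n/\log(p/s)$, and no method avoids it.

The results have several limitations. They concern the list of discoveries, so they do not replace the limit theorem of McKennan & Nicolae (2019) for a prespecified unit and a fixed support. The false discovery guarantee in Theorem 1 requires the oracle to have some power. The proof shows that this proviso can be dropped if the grid in Algorithm 2 is stopped at a known admissible value of order $s/p$. The constants were chosen to simplify the proofs, and our error bounds decay only as powers of $\log(p/s)$. We have not studied numerical performance. Finally, for $K=1$ there remains a logarithmic gap between Theorems 1 and 2.

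## Supplementary material

### Preliminaries

We use the following standard facts.

- If $\varphi$ is a 1-Lipschitz function of a standard normal vector, then $\operatorname{var}\varphi\le1$ and $\mathrm{pr}(|\varphi-\mathbb E\varphi|>y)\le2e^{-y^2/2}$.
- A $k\times n$ standard normal matrix has operator norm $O_P(k^{1/2}+n^{1/2})$. If $k=o(n)$, its smallest singular value is $\{1+o_P(1)\}n^{1/2}$.
- For independent random signs $\varsigma_g$ and 1-Lipschitz functions $\varphi_g$ vanishing at zero, $\mathbb E\sup_y|\sum\varsigma_g\varphi_g(y_g)|\le2\mathbb E\sup_y|\sum\varsigma_gy_g|$, where $y$ ranges over any bounded set (Ledoux & Talagrand, 1991, Theorem 4.12).
- A sum of $k$ variables in $[0,1]$, independent or drawn without replacement, deviates from its mean by more than $y$ with probability at most $2e^{-2y^2/k}$. For independent variables with other ranges, $k$ is replaced by the sum of the squared ranges (Hoeffding, 1963).
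- For probability laws $P_1$ and $P_0$, the entropy inequality states that $\mathbb E_1\varphi\le\mathrm{KL}(P_1\|P_0)+\log\mathbb E_0e^\varphi$.

In the setting of Section 3.2, every admissible $\delta$ satisfies $\delta\ge s/p$. Hence $s\le s_\delta$ and $t\le t_*$. Since $\delta\log(1/\delta)$ is increasing near zero, we have $t\to\infty$, $h\to0$ and $\epsilon\to0$ uniformly. Also $s\ge n/t_*^2\ge t^2$ for large $n$. For fixed $c>0$, both $\delta^c$ and $e^{-cht}\le e^{-ct^{1/2}}$ decay faster than every power of $1/t$.

We prove the four lemmas and Theorem 1 first, and then the remaining results.

### Proof of Lemma 1

Let $\rho=p^{-1}\sum_g\sigma_g^2$ and $U=p^{-1}\sum_gu_gu_g^T$, so that $\mathbb EG=U+\rho I$. We have
$$
(n/N)^{1/2}=\epsilon\delta^{1/4}t\le\eta^8t.
$$
Since $\mathbb E\|v_g\|^4\lesssim n^2$, independence gives $\mathbb E\|G-\mathbb EG\|_F^2\lesssim n^2/N$. Thus $\Delta_0=m^{-1/2}\|G-\mathbb EG\|_F$ satisfies $\mathbb E\Delta_0\lesssim\eta^8t$.

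The kernel of $U$ has dimension at least $m$. Comparing $P$ with a rank $m$ projection into this kernel gives
$$
\rho+\operatorname{tr}(PU)/m-\Delta_0\ \le\ \hat\rho\ \le\ \rho+\Delta_0. \tag{S1}
$$

Next put $b_g(a)=(a_*-a)^Tu_g$ and $\Psi(a)=p^{-1}\sum_g\phi\{b_g(a)\}$. The function $\Psi$ is convex, $\Psi(a_*)=0$, and $p^{-1}\sum_g|b_g(a)|\le1+\Psi(a)$. Define
$$
\Delta_1=\sup_{a\in\mathbb A}\frac{\big|f(a)-f(a_*)-\Psi(a)-\rho(\|a\|^2-\|a_*\|^2)\big|}{1+\Psi(a)}.
$$
We show that $\mathbb E\Delta_1\lesssim\eta^4t^2$ by bounding three errors.

First, $\phi$ is $2H$-Lipschitz. Symmetrization and contraction therefore bound the expected supremum of the centred process $f(a)-f(a_*)$ by a constant times
$$
Ht^{1/4}N^{-1}\,\mathbb E\Big\|\sum_{g\in\mathcal P}\varsigma_gv_g\Big\|\lesssim Ht^{1/4}(n/N)^{1/2}\le\eta^4t^{5/4}.
$$

Second, the mean of that process is
$$
p^{-1}\sum_g\mathbb E\big[\phi\{\theta_g+e_g+(a_*-a)^Tv_g\}-\phi(\theta_g+e_g)\big].
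$$
Setting $\theta_g=0$ changes the $g$th term by at most $4H\delta\,\mathbb E|(a_*-a)^Tv_g|\lesssim H\delta\{|b_g(a)|+t^{1/4}\}$.

Third, for real $b$ and $\xi$, the quantity $\phi(b+\xi)-\phi(b)-\phi'(b)\xi$ lies in $[0,\xi^2]$, and equals $\xi^2$ when $|b|+|\xi|\le H$. Taking $\xi=\xi_{g0}-a^T\xi_g$ gives
$$
\big|\mathbb E\phi(b+\xi)-\phi(b)-\sigma_g^2(1+\|a\|^2)\big|\le H^{-1}\mathbb E\{\xi^2(|b|+|\xi|)\}\lesssim\eta^4t^{3/4}(1+|b|).
$$
Applying this at $a$ and at $a_*$, and averaging over $g$, proves the bound on $\mathbb E\Delta_1$.

By Markov's inequality, $\Delta_0$ and $\Delta_1$ are both at most $\eta^3$ with probability $1-O(\eta t^2)\ge1-t^{-10}$. Work on this event. By (S1), $\eta'=\eta+\rho-\hat\rho$ lies in $[\eta/2,2\eta]$. Put $d=a_*-\hat a$ and $\lambda=\eta'/\rho\in(0,1)$. Convexity of $f$ and the defining property of $\hat a$ give
$$
f(\hat a+\lambda d)-f(\hat a)\ge\lambda\{2(\rho-\eta')\hat a^Td-\eta^3\}.
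$$
On the other hand, $\Psi(\hat a+\lambda d)\le(1-\lambda)\Psi(\hat a)$, so
$$
f(\hat a+\lambda d)-f(\hat a)\le-\lambda\Psi(\hat a)+\rho(2\lambda\hat a^Td+\lambda^2\|d\|^2)+2\eta^3\{1+\Psi(\hat a)\}.
$$
Combine these, divide by $\lambda$, and use $2\hat a^Td+\|d\|^2=\nu^2-\hat\nu^2$. The result is
$$
\Psi(\hat a)\le\eta'(\nu^2-\hat\nu^2)+O(\eta^2)\{1+\Psi(\hat a)\}.
$$
Hence $\Psi(\hat a)\lesssim\eta$ and $\hat\nu^2\le\nu^2+O(\eta)$. By (S1), also $\operatorname{tr}(PU)/m\le2\eta^3$. The number of irregular units is therefore at most $pt^4\Psi(\hat a)+2pt^2\eta^3\le\delta^{1/40}p$. $\square$

### Proof of Lemma 2

Sums run over the units visited. Put $\tau=t^{1/2}$ and $d_g=a_*-a_g$, so that $r_g-\theta_g=e_g+d_g^Tv_g$. Let $X_g=(|r_g-\theta_g|-\tau)_+$.

Let $\chi_g$ be either identically one, or equal to $1\{q_g\ge q_*\}$. In both cases $\chi_g$ is non-decreasing in $g$. By (i), $(\chi_g,X_g,e_g)$ is independent of $I_g$.

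Since $a_*\in\mathbb A$, the squared distance to $a_*$ after the update at $g$ is at most
$$
\|d_g\|^2-2\gamma\psi_gd_g^Tv_g+\gamma^2\psi_g^2\|v_g\|^2.
$$
Telescoping from the first unit with $\chi_g=1$ gives
$$
\sum_g\chi_g\psi_gd_g^Tv_g\lesssim\Lambda/\gamma+\gamma\sum_g\chi_g\psi_g^2\|v_g\|^2, \tag{S2}
$$
where $\Lambda=1$ if $\chi_g\equiv1$, and $\Lambda=t^{1/2}$ otherwise.

By (ii) and the Cauchy–Schwarz inequality,
$$
\mathbb E(\chi_g\psi_g^2\|v_g\|^2)\lesssim n\{\mathbb E(\chi_gF_g)+\kappa^2+\delta^2\}.
$$
We have $1/\gamma=\epsilon ts_\delta$ and $\gamma n=\epsilon t$, and $p\kappa^2$ is negligible. The expected right side of (S2) is thus at most a constant times $\epsilon t(\Lambda s_\delta+\mathbb E\sum\chi_gF_g)$, plus a negligible term.

For the left side, if $I_g=0$ then $\operatorname{sign}(r_g)d_g^Tv_g\ge|r_g|-|e_g|$, and hence
$$
\psi_gd_g^Tv_g\ge F_g(|r_g|-|e_g|)+\kappa X_g-\kappa(|e_g|-\tau)_+.
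$$
If $I_g=1$, then $|\psi_g|\le2$ gives
$$
\psi_gd_g^Tv_g\ge-2(X_g+\tau+|e_g|).
$$
Now $\kappa(1-\pi_g)-2\pi_g\ge\kappa/2$, and $\kappa\sum\mathbb E(|e_g|-\tau)_+\lesssim s_\delta t^4e^{-ct}$ is negligible. Taking expectations, we obtain, up to a negligible term,
$$
\mathbb E\sum_{g\notin S}\chi_gF_g(|r_g|-|e_g|)+\frac\kappa2\,\mathbb E\sum_g\chi_gX_g\ \lesssim\ \epsilon t\Big(\Lambda s_\delta+\mathbb E\sum_g\chi_gF_g\Big)+\tau s. \tag{S3}
$$
We will also use that $\sum_g\mathbb E[|e_g|1\{|e_g|>c't\}]$ is negligible for a large enough constant $c'$.

Take $\chi_g=1\{q_g\ge q_*\}$, and let $V=\sum_{g\notin S}\chi_gF_g$. Let $\mathcal E_g$ be the event that $\hat\sigma_g<c$, or that $g\in\mathcal D\setminus S$ and $|e_g|>(q_*-t/1000)\hat\sigma_g$. By (ii), (iii) and the preceding remark, $\sum_g\mathbb E\{(t+|e_g|)1_{\mathcal E_g}\}$ is negligible. Outside $\mathcal E_g$, a unit counted by $V$ has $|r_g|-|e_g|\ge ct/1000$. The first term of (S3) is therefore at least $ct\,\mathbb EV/1000$, less a negligible term.

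Since $\mathbb E\sum\chi_gF_g\le\mathbb EV+s$ and $\epsilon\to0$, we conclude that
$$
\mathbb EV\lesssim\Lambda\epsilon s_\delta+st^{-1/2}+s_\delta t^{-10}.
$$
When $q_*=t/2$ we have $\chi_g\equiv1$, and this is (c).

In general it gives $\mathbb E\sum\chi_gF_g\lesssim t^{1/2}s_\delta$. There are at most $s_\delta q_*+1$ flags with $\chi_g=0$, and
$$
\max_gq_g\le q_*+\Big(1+\sum_g\chi_gF_g\Big)\Big/s_\delta.
$$
Part (a) follows, using Markov's inequality for its second claim.

Finally take $\chi_g\equiv1$ in (S3). Its first term is at least $-\mathbb E\sum F_g|e_g|$, and $\mathbb E\sum F_g|e_g|\lesssim s_\delta t^2$ by (a). The right side is also $O(s_\delta t^2)$. Hence $\mathbb E\sum X_g\lesssim s_\delta t^2/\kappa=pt^{-2}$. The expectation in (b) is at most $\sum_g\pi_g\mathbb EX_g/\tau\lesssim st^{-2}$. $\square$

### Proof of Lemma 3

Condition on a good pilot. The other units are still independent and have their original distributions. Property (i) follows from (3) and the order in which units are visited.

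The scale $\hat\sigma_g$ is an $m^{-1/2}$-Lipschitz function of $\xi_g$, with second moment $\sigma_g^2+\|Pu_g\|^2/m$. It is within $3\sigma_gtm^{-1/2}$ of the square root of this moment on an event $\mathcal G_g$ of probability at least $1-2\delta^4$. Both $tn^{-1/2}$ and $t^{-2}$ are at most $h^2/t$. Hence, on $\mathcal G_g$,
$$
\hat\sigma_g/\sigma_g\ge1-O(h^2/t),\quad\text{and}\quad\hat\sigma_g/\sigma_g=1+O(h^2/t)\ \text{ if $g$ is regular}. \tag{S4}
$$
Together with Gaussian concentration for $\|v_g\|$, this gives (ii).

Write
$$
T_g=\frac{\sigma_g}{\hat\sigma_g}\Big\{\frac{\theta_g+b_g(\hat a)}{\sigma_g\hat\nu}+W_g\Big\},\qquad W_g=\frac{\xi_{g0}-\hat a^T\xi_g}{\sigma_g\hat\nu}\sim N(0,1). \tag{S5}
$$
On $\mathcal G_g$, a regular null unit in $\mathcal D_1$ has $|W_g|\ge t+h/2$. The expected number of such units is at most $2s_\delta e^{-ht/2}$.

On $\mathcal G_g$, a unit with $|e_g|>0.991\nu t\hat\sigma_g$ has $|e_g|>0.99\nu t\sigma_g$. The expected number of irregular units with this property is at most
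$$
2p\,\delta^{1/40}\delta^{0.9801}\le2s_\delta\delta^{0.005}.
$$
Both counts are negligible, as is $\sum_g\mathrm{pr}(\mathcal G_g^c)$. This proves the claim about $\mathcal D_1$. Lemma 2 now applies to the first sieve with $q_*=0.992\nu t$, and shows that its flags satisfy $\mathbb E\sum F_g\lesssim s_\delta t$.

To treat $\mathcal D_2$, we compare the chance that a null unit enters it with a large oracle error to the chance that the first sieve flags the unit. Fix $g$, and condition also on the earlier units and on $I_g=0$. The values $a_g$ and $q_g$ of the first sieve are then fixed. Consider the event
$$
\mathcal H_g=\{g\in\mathcal D_2,\ \hat\sigma_g\ge\sigma_g/2,\ e_g>t\sigma_g/5\}.
$$
Let $w=(1,-a_*)/\nu$, a unit vector. Translate the noise vector $(\xi_{g0},\xi_g)$ by $-\sigma_ghw/2$, and use primes for the translated quantities. On $\mathcal H_g$ the translation has length at most $h\hat\sigma_g$. Therefore $\hat\sigma_g'\le(1+hm^{-1/2})\hat\sigma_g$, and
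$$
|z_g'-\hat a^Tv_g'|/\hat\nu\ \ge\ (t+2h)\hat\sigma_g\ \ge\ (t+h)\hat\sigma_g',
$$
because $t+h\le m^{1/2}$. Similarly, since $q_g\ge t/2$,
$$
|r_g'|\ \ge\ \{(1+h)q_g-h(1+t^{1/4})\}\hat\sigma_g\ \ge\ (1+h/2)q_g\hat\sigma_g\ \ge\ q_g\hat\sigma_g'.
$$
The translation thus maps $\mathcal H_g$ into $\{F_g=1\}$. On $\mathcal H_g$, the normal density at the original point divided by that at the translated point is
$$
\exp\Big(-\frac{he_g}{2\sigma_g\nu}+\frac{h^2}8\Big)\le\exp\Big(1-\frac{ht}{10\nu}\Big).
$$
It follows that $\mathrm{pr}(\mathcal H_g)\le e^{1-ht/(10\nu)}\mathrm{pr}(F_g=1)$, conditionally. The opposite translation handles $e_g<-t\sigma_g/5$.

Remove the conditioning on the earlier units and on $I_g$, and sum over $g$. The expected number of null units in $\mathcal D_2$ with $|e_g|>0.499t\hat\sigma_g$ is at most a constant times $e^{-ht/(10\nu)}s_\delta t+p\delta^4$. This is negligible. $\square$

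### Proof of Lemma 4

Inequality (4) is Lemma 2(c) for the second sieve, which applies by Lemma 3.

For (5), with $W_g$ as in (S5), define
$$
\mathcal U=\big\{g\in S\setminus\mathcal P:\ \mu_g\ge0.999t,\ \ \min(\mu_g,2t)+\operatorname{sign}(\bar\beta_g)W_g\ge t+4h\big\}.
$$
Given the pilot, $|\mathcal U|$ is a sum of independent indicators. Its variance is at most $s$. Its mean is at least $\sum_{g\notin\mathcal P}\pi_g\{\Phi(\mu_g-t)-3h\}$, because $\Phi$ is $0.4$-Lipschitz and $\Phi(-t/1000)\le h$. Also $\mathbb E\sum_{g\in\mathcal P}\pi_g=\delta^{1/2}s$, $t\le t_*$ and $h^2s\ge t$. By the inequalities of Markov and Chebyshev, $|\mathcal U|\ge\Pi-5hs$ with probability $1-O(1/t)$.

Assume the pilot is good. Delete from $\mathcal U$ every unit that is irregular, or for which $\mathcal G_g$ fails, or that has $|r_g-\theta_g|>2t^{1/2}$ in either sieve. By Lemma 1, Assumption 2 and Lemma 2(b), the expected number deleted is $O(st^{-2})$. It exceeds $hs$ with probability $O(t^{-3/2})$. By Lemma 2(a), the thresholds in both sieves stay at or below $0.993\nu t$ with probability $1-O(t^{-1/2})$.

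On these events consider a remaining unit. Since $\nu/\hat\nu\ge1-O(\eta)$, equations (S4) and (S5) give
$$
|T_g|\ge\{1-O(h^2/t)\}\{t+4h-O(t^{-2})\}\ge t+3h.
$$
In both sieves,
$$
|r_g|\ge0.999\nu t\sigma_g-2t^{1/2}\ge(1+h)q_g\hat\sigma_g.
$$
The unit therefore enters $\mathcal D_2$ and is flagged by the second sieve. $\square$

### Proof of Theorem 1

Since $s\to\infty$, we have $|S|/s\to1$ in probability.

*The oracle.* Let $\mathcal N(y)$ count those of the $p$ independent uniform variables $2\Phi\{-|e_g|/(\sigma_g\nu)\}$ that are at most $y$. Put $R=|\mathcal R_{\rm or}|$ and $c_\alpha=4/(1-\alpha)$. If $|S|\le2s$ and $R\ge c_\alpha s$, then at $y=\alpha R/p$,
$$
\frac{\mathcal N(y)}{py}\ge\frac{R-2s}{\alpha R}\ge\frac{1+\alpha}{2\alpha}>1.
$$
The process $\mathcal N(y)/(py)$ is a reverse martingale with mean one and variance at most $1/(py)$. Doob's inequality on $y\ge\alpha c_\alpha s/p$ shows that this event has probability $O(1/s)$.

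Thus $R<c_\alpha s$ with probability tending to one. Since $\Phi(-t_*+t_*^{-1/2})/(s/p)\to\infty$, every oracle discovery then has absolute $z$-score at least $t_*-t_*^{-1/2}$. The expected number of non-null units with such a score is at most $\Pi+o(s)$. Hence
$$
\mathrm{pow}(\mathcal R_{\rm or})\le\Pi/s+o(1). \tag{S6}
$$
The power claim is trivial along subsequences where the oracle's power vanishes. For both claims we may therefore assume that $\liminf\Pi/s>0$.

*The selected value is admissible.* The smallest admissible grid value has $s_\delta\le2c_1s$. By (5), it passes the test in step 5 with probability tending to one. On that event the selected value $\hat\delta$ exists and is admissible.

*False discoveries.* If $\hat\delta=\delta$, the false discovery proportion is at most $|\mathcal R_\delta\setminus S|/\{(\epsilon^{1/2}+t^{-1/4})s_\delta\}$. By Lemma 1 and (4),
$$
\mathrm{FDR}(\hat{\mathcal R})\lesssim o(1)+\sum_\delta\Big\{\epsilon^{1/2}+\frac s{s_\delta}t^{-1/4}+t^{-9}\Big\},
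$$
where the sum is over admissible grid values. Both $\epsilon^{1/2}$ and $s/s_\delta$ decrease geometrically as $\delta$ doubles, so the first two terms sum to $o(1)$. Along the grid, $t^2=2\log(1/\delta_0)+2j\log2$. The third term therefore also sums to $o(1)$, because $\delta_0\to0$.

*Power.* With probability tending to one, the false discovery proportion is at most $1/2$ and $|S|\le2s$. Then $|\hat{\mathcal R}|\le4s$, and step 5 forces $s_{\hat\delta}\le4st_*^{1/4}$. Only $O(\log t_*)$ admissible grid values satisfy this bound, and they have $t/t_*\to1$ uniformly. A union bound in (5) gives $|\hat{\mathcal R}\cap S|\ge\Pi-o(s)$ with probability tending to one. Comparison with (S6) completes the proof. $\square$

### Proof of Proposition 1

By (2) and $s/p\to0$, we have $n=o(p)$. Choose $k$ with $k/s\to\infty$ and $kt_*^2=o\{(np)^{1/2}\}$, so that $k=o(p)$. Let $J=\{1,\ldots,k\}$ and $\theta=2t_*$, and let $\omega$ be uniform on the unit sphere of $\mathbb R^{n-1}$. Set
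$$
C=x/\|x\|+A\omega,\qquad\ell_g=2\theta1\{g\in J\},\qquad\bar\beta_g=\theta/\|x\|,\qquad\pi_g=\frac{s1\{g\notin J\}}{p-k}.
$$
Assumptions 1 and 2 hold with $\nu^2=2$. Since $\mu_g=2^{1/2}t_*$, almost all non-null $P$ values are $o(s/p)$, and the oracle's power tends to one.

Condition on $S$, with $|S|\le2s$. The rows in $S$ do not depend on $\omega$. The other $p'\ge p/2$ rows have a rank one mean with squared Frobenius norm $\Lambda=8k\theta^2$. Multiplying their matrix on the left by a uniformly random orthogonal matrix leaves $Y^TY$ unchanged, and makes the left singular vector of the mean uniform. Given $\omega$, the likelihood ratio of the rotated matrix against pure noise has second moment
$$
\mathbb E\exp(\Lambda o_1^To_2)\le\exp\{\Lambda^2/(2p')\},
$$
where $o_1$ and $o_2$ are independent uniform unit vectors in $\mathbb R^{p'}$. The law of $(\omega,Y^TY)$ therefore has Kullback–Leibler divergence at most $\Lambda^2/p=o(n)$ from a law under which $\omega$ is uniform and independent of $Y^TY$.

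Let $\tilde P$ project onto the subspace, of dimension $r=o(n)$, used by the adjustment. Under independence, a $\chi^2_r$ variable can be written as $\|\tilde P\omega\|^2$ times an independent $\chi^2_{n-1}$ variable. Jensen's inequality then gives
$$
\mathbb E\exp\{(n-1)\|\tilde P\omega\|^2/4\}\le2^{r/2}.
$$
By the entropy inequality, $\mathbb E\|\tilde P\omega\|^2\to0$ under the true law. Hence $\hat a^T\omega=o_P(1)$.

Apart from the noise $\xi_{g0}-\hat a^T\xi_g$, the estimates equal $2\theta(1-\hat a^T\omega)$ on $J$ and $\theta$ on $S$. By the operator norm bound, the sum of the squared noise terms is $O_P(k+n)=o_P(k\theta^2)$ on $J$, and $O_P(s+n)=o_P(s\theta^2)$ on $S$. A cut-off of at most $3\theta/2$ thus selects all but $o_P(k)$ units of $J$, and has false discovery proportion $1-o_P(1)$. A larger cut-off selects only $o_P(s)$ units of $S$. $\square$

### Proof of Theorem 2

Put $\theta=2Dt_*$ and $\bar\beta_g=\theta/\|x\|$. Let $J$ be a uniformly random set of $k\le p/2$ units, and let $\pi_g=s1\{g\notin J\}/(p-k)$. Given $\mathcal B=J\cup S$, the set $J$ is uniform among the subsets of $\mathcal B$ of size $k$.

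Suppose that the data are independent of $J$ given $\mathcal B$. Conditionally on the data and $\mathcal B$, a non-empty $\mathcal R$ then has expected false discovery proportion at least $k/|\mathcal B|$, while an empty one has no power. By Jensen's inequality, the average risk is at least
$$
\mathbb E\frac k{k+|S|}\ge\frac k{k+s}. \tag{S7}
$$

To obtain this independence, let $k=\min\{\lfloor n/(8\theta^2)\rfloor,\lfloor p/2\rfloor\}$. Give each $g\in J$ its own column of $C$, equal to $\theta x/\|x\|+\omega_g$, where the $\omega_g\sim N(0,I_n)$ are independent. Let unit $g$ have loading one on that column and $\sigma_g^2=1$. All other loadings are zero, and $\sigma_g^2=2$ outside $J$. After averaging over the $\omega_g$, the rows are independent with
$$
y_g\sim N\big(\theta1\{g\in\mathcal B\}x/\|x\|,\ 2I_n\big),
$$
as required.

It remains to check that the model lies in $\mathcal M_D$ with probability tending to one. We have $k\to\infty$, $k=o(n)$ and $\theta^2=o(n)$. With probability tending to one, every column of $C$ has squared norm at most $4n$, the smallest eigenvalue of $C_2^TC_2$ is at least $n/2$, and $\|C^Tx\|^2/\|x\|^2\le4k\theta^2$. Then $\|a_*\|^2\le8k\theta^2/n\le1$, so $\nu^2\le2$ and $\mu_g\ge Dt_*$. Since $8\theta^2=64D^2\log(p/s)$, inequality (S7) gives the first claim.

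For the second claim, fix an integer $j$ and let $k=\lfloor js\rfloor$. Take $\sigma_g=1$, $\ell_g=\theta1\{g\in J\}$ and $C=x/\|x\|+A\omega$, with $\omega\sim N(0,I_{n-1}/n)$. Then $\nu^2=1+\|\omega\|^{-2}\to2$ in probability, and the model lies in $\mathcal M_D$ with probability tending to one.

Let $P_1$ be the joint law of $J$, $S$ and the data. Let $P_0$ be the same law with every $v_g$ replaced by independent standard normal noise. Under $P_1$, given $J$, the $n-1$ columns of $YA$ are independent $N(0,I+\theta^21_J1_J^T/n)$ vectors. Therefore
$$
\mathrm{KL}(P_1\|P_0)=\frac{n-1}2\Big\{\frac{k\theta^2}n-\log\Big(1+\frac{k\theta^2}n\Big)\Big\}\le\frac{k^2\theta^4}{4n}=o(s).
$$

Put $X=|\mathcal R\cap S|-|\mathcal R\cap\mathcal B|\,|S|/|\mathcal B|$. Under $P_0$, given the data and $\mathcal B$, the set $S$ is a uniform subset of $\mathcal B$ of size $|\mathcal B|-k$. Hoeffding's inequality gives $\mathbb E_0\exp\{X^2/(|S|\vee1)\}\le3$. By the entropy inequality, $X=o_P(s)$ under $P_1$. Thus
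$$
|\mathcal R\cap S|\le|\mathcal R|\Big\{\frac1{j+1}+o_P(1)\Big\}+o_P(s).
$$
Whenever $|\mathcal R\cap S|$ exceeds a fixed positive multiple of $s$, the false discovery proportion is at least $j/(j+1)-o_P(1)$. The average risk is consequently at least $j/(j+1)-o(1)$, and $j$ is arbitrary. $\square$

### Proof of Theorem 3

(a) By Hoeffding's inequality, the event $x^T(x-\varpi)\ge c_2n/2$ has probability tending to one. Condition on it. We use the weights of Robins et al. (1992), normalized as
$$
w=\frac{\|x\|(x-\varpi)}{x^T(x-\varpi)},\qquad a_*=-A^Tw.
$$
Then $w=x/\|x\|-Aa_*$ and $\|a_*\|\le\|w\|\le2/c_2$. Writing $M_g$ for the $g$th row of $M$, we have
$$
z_g=\theta_g+a_*^Tv_g+e_g,\qquad v_g=A^TM_g,\qquad e_g=w^TM_g.
$$
Here $a_*$, $v_g$ and $e_g$ are functions of $x$, which is independent of the indicators, and $\|v_g\|^2\le n$.

Since $|e_g|\le2c_2^{-1}n^{-1/2}|(x-\varpi)^TM_g|$, Hoeffding's inequality gives the conditional bound
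$$
\mathrm{pr}(|e_g|>y)\le4\exp(-c_2^2y^2/2).
$$
At $y=0.499t\hat\sigma_g=1.497t/c_2$, this is at most $4\delta^2$. The set of all units is therefore clean at level $0.499t$, and Lemma 2 applies with $q_*=t/2$.

By part (c) of that lemma, the expected number of false discoveries is $o(s)$. By part (a), $q_g\hat\sigma_g\le1.503t/c_2$ for all $g$ with probability tending to one. Since $\|x\|^2\ge c_2n/2$, every non-null unit has $|\theta_g|\ge2t/c_2$. By part (b), all but $o_P(s)$ non-null units are flagged. Hence the risk tends to zero.

(b) Here $\log(p/s)=o(n)$ and $\log s=O(\log n)$, so $\log p=o(n)$ and $\bar\beta=D\{\log(p/s)/n\}^{1/2}\to0$. Draw $J$ and $S$ as in the proof of Theorem 2, with $k=\min\{\lfloor c/\bar\beta^2\rfloor,\lfloor p/2\rfloor\}$ for a small constant $c$. Let the $x_i$ be independent $\mathrm{Bernoulli}(1/2)$ variables, and put
$$
M_{gi}=\omega_{gi}+\bar\beta x_i1\{g\in J\},
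$$
where the $\omega_{gi}\sim N(0,1/4)$ are independent. The data depend on $(J,S)$ only through $J\cup S$, so (S7) applies.

Given $J$ and $M$, the $x_i$ are independent of each other and of $S$, with probabilities satisfying
$$
\operatorname{logit}\varpi_i=4\bar\beta\sum_{g\in J}(M_{gi}-\bar\beta/2).
$$
Given $J$, these logits are independent draws from an equal mixture of $N(\pm2k\bar\beta^2,4k\bar\beta^2)$. As $c\to0$, $\mathbb E\{\varpi_i(1-\varpi_i)\}$ tends to $1/4$ uniformly in $n$. For small enough $c$, the overlap condition therefore holds with probability tending to one. So does the bound on the rows of $M$, by Gaussian concentration and $\log p=o(n)$.

The minimax risk is thus at least $k/(k+s)-o(1)$. This is bounded away from zero when $s\log(p/s)=O(n)$. $\square$
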